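\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}\def\T{{\mathbb T}}
\def\F{{\mathbb F}}\def\K{{\mathbb K}}\def\E{{\mathbb E}}\def\PP{{\mathbb P}}
\def\cO{{\mathcal O}}\def\cB{{\mathcal B}}\def\cC{{\mathcal C}}
\def\cF{{\mathcal F}}\def\hh{{\mathfrak h}}
\def\bx{{\mathbf x}}\def\by{{\mathbf y}}\def\bz{{\mathbf z}}
\def\bc{{\mathbf c}}\def\bh{{\mathbf h}}\def\bg{{\mathbf g}}\def\bv{{\mathbf v}}
\def\eps{\varepsilon}\def\le{\leqslant}\def\ge{\geqslant}
\DeclareMathOperator{\mes}{mes}

\begin{document}
\title[Polynomial hashing]{Polynomial hashing and a Vinogradov system\\
over arbitrary sets of residues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
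We obtain an essentially sharp bound for the number of solutions of the
congruences $h_1x_1^j+\ldots+h_sx_s^j\equiv 0\pmod p$ $(0\le j\le k)$, where the
$h_i$ are small integers and the $x_i$ lie in an arbitrary small set of
residues. It follows that Carter--Wegman hashing of degree $k$ has expected
maximum load $O(N^{2/((k+1)(k+2))+\eps})$ on every set of $N$ keys in $\F_p$,
once $p$ exceeds a fixed power of $N$. For such primes we also show that two is
the least degree for which linear probing builds a table in linear expected
time, and that degree three gives constant expected time for every search.
\end{abstract}
\maketitle

\section{Introduction}
A random polynomial of degree $k$ over a prime field takes independent values at
any $k+1$ points. Since the work of Carter and Wegman \cite{CW1,CW2} this has
made it the standard example of a hash function, and for $k\ge2$ its performance
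on arbitrary sets of keys has been analysed through this property. Vinogradov's
mean value theorem suggests that the polynomial should imitate independence of
order about $\frac12k^2$. However, the proofs of that theorem \cite{BDG,Woo3}
sort the variables into nested intervals or congruence classes compatible with
the ring operations, and an arbitrary subset of $\F_p$ has no structure of this
kind. In this paper we overcome the difficulty for the mean values that govern
hashing.

Throughout, we write
\[
\kappa=\tfrac12k(k+1)\quad\text{and}\quad s_0=\kappa+k+1=\tfrac12(k+1)(k+2).
\]
Let $p$ be a prime, let $A$ be a set of $N\ge1$ elements of $\F_p$, and let $H$
be a natural number. Denote by $T_{s,k}(A;H)$ the number of solutions of
\begin{equation}\label{1.1}
h_1x_1^j+\ldots+h_sx_s^j\equiv0\pmod p\quad(0\le j\le k),
\end{equation}
with $x_i\in A$, $h_i\in\Z$ and $|h_i|\le H$. Our principal estimate is proved
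in \S8.

\begin{theorem}\label{t1}
Let $s$ and $k$ be natural numbers and let $\eps>0$. There is a number
$C=C(s,k,\eps)$ such that, whenever $p\ge(2NH)^C$, one has
\[
T_{s,k}(A;H)\ll(NH)^\eps\bigl(N^s+NH^{s-1}+N^{s-\kappa}H^{s-k-1}\bigr).
\]
The implicit constant depends only on $s$, $k$ and $\eps$.
\end{theorem}

Each term is necessary. The first counts the solutions with $\bh=\mathbf 0$, and
the second those with $x_1=\ldots=x_s$. The box principle supplies the third
when $A=\{1,\ldots,N\}$. It also gives $T_{s,k}(A;H)\gg(NH)^sp^{-k-1}$, so some
polynomial lower bound on $p$ is required. Our value of $C$ is not explicit.

With $A$ an interval of integers, equations of the shape (\ref{1.1}) occur in
the work of Brandes and Wooley \cite{BW} on Vinogradov's system without its
linear equation; see also Wooley's recent paper \cite{Woo4}. The point of
Theorem \ref{t1} is that nothing is assumed about $A$ beyond its size. For the
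classical Vinogradov system over arbitrary sets, Cushman, Demeter and Wu
\cite{CDW} have obtained the sharp quadratic estimate in $\R$, and Lewko
\cite{Lew} has obtained weaker quadratic estimates in $\F_p$. Theorem \ref{t1}
gives no information on that system.

Now let $P$ be chosen uniformly from the polynomials over $\F_p$ of degree at
most $k$, and represent its values by integers in $[0,p)$. The keys $x\in A$ are
assigned to $m$ cells by one of the rules
\begin{equation}\label{1.2}
\hh(x)=\lfloor mP(x)/p\rfloor\qquad\text{or}\qquad\hh(x)=P(x)\bmod m.
\end{equation}
The \emph{load} of a cell is the number of keys assigned to it.

\begin{theorem}\label{t2}
Let $k\ge1$ and $\eps>0$. There is a number $C=C(k,\eps)$ such that, whenever
$N\le m$, $p\ge(2m)^C$ and $L\ge k+1$, the probability that a given cell has
load at least $L$ is
\[
O\bigl(m^\eps(N/m)^{k+1}L^{-s_0}\bigr).
\]
\end{theorem}

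Independence alone gives the exponent $k+1$ in place of $s_0$. No exponent
larger than $s_0$ is possible, since the first rule in (\ref{1.2}) sends all of
$1,\ldots,N$ to the cell $0$ with probability $\gg m^{-k-1}N^{-\kappa}$.

\begin{corollary}\label{c3}
When $m=N$ and $p\ge(2N)^{C(k,\eps)}$, the expected maximum load is
$O(N^{2/((k+1)(k+2))+\eps})$.
\end{corollary}

The classical bound is $O(N^{1/(k+1)})$. This is best possible for general
$(k+1)$-independent families, as shown by Alon et al.\ \cite{Alon} for $k=1$ and
by Knudsen and St\"ockel \cite{KS} for all $k$. For linear polynomials, Knudsen
\cite{Knu} proved the bound $O((N\log N)^{1/3})$ for all $p\ge N$; lower bounds
are given in \cite{Bak}. When $k\ge2$ we know of no earlier improvement on the
classical bound that holds for all sets of keys in $\F_p$. For $k=2,3,4$ the
corollary replaces the exponents $\frac13,\frac14,\frac15$ by
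$\frac16,\frac1{10},\frac1{15}$. We do not claim that these are the true
exponents for the maximum load.

Our second application concerns linear probing. Here the cells are arranged
cyclically, and each key $x$ is stored in the first vacant cell at or after
$\hh(x)$. The cost of an operation is the number of cells inspected.

\begin{theorem}\label{t4}
There is an absolute constant $C$ with the following property. Let $0<\tau<1$,
$N\le(1-\tau)m$ and $p\ge m^C$, and put $\hh(x)=\lfloor mP(x)/p\rfloor$.
\begin{enumerate}
\item[(a)] When $k=2$, the expected cost of inserting all of $A$ is $O_\tau(m)$.
\item[(b)] When $k=3$, the expected cost of searching for, or inserting, any
given key in the table holding $A$ is $O_\tau(1)$.
\end{enumerate}
\end{theorem}

The conclusion of (a) is false for $k=1$, so the least degree for which it holds
is exactly two. The earlier results require degree three in (a) and degree four
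in (b), and rest on $4$-independence and $5$-independence respectively (see
Pagh, Pagh and Ru\v zi\'c \cite{PPR} and P\v atra\c scu and Thorup \cite{PT}).
It is shown in \cite{PT} that less independence does not suffice in general. We
leave open whether (b) holds for $k=2$.

After some preliminaries in \S2, we use Wooley's efficient congruencing method
in \S3 to prove a decoupling inequality over local fields. A weighted form is
derived in \S4. In \S5 a dilation argument turns it into a sharp estimate for
sets that are well separated in such a field. We show in \S6 that a subset of
$\F_p$ bound together by enough short relations may be lifted to a set of this
type. The conditioning process of \S7 reduces an arbitrary set to such subsets.
Theorems \ref{t1} and \ref{t2} are deduced in \S8, and Theorem \ref{t4}, which
needs only the lifting process, is proved in \S9.

\section{Preliminaries}
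We put $e(z)=e^{2\pi iz}$ and $\T=\R/\Z$, and write $\|\theta\|$ for the
distance from $\theta$ to $\Z$. Compact groups carry their Haar probability
measures. Implicit constants may depend on $s$, $k$, $\eps$ and the field $\K$
introduced below. We write
\[
\gamma(z)=(1,z,\ldots,z^k).
\]
Over any field, the values of $\gamma$ at $k+1$ distinct points are linearly
independent.

We shall use the kernel
\[
\phi_H(\theta)=4H^{-2}\Bigl|\sum_{h=1}^He(h\theta)\Bigr|^2 .
\]
It takes values in $[0,4]$, has mean $4/H$, and is at least $1$ when
$\|\theta\|\le1/(4H)$. Its Fourier coefficients lie in $[0,4/H]$ and vanish for
$|h|\ge H$.

\begin{lemma}\label{l2.1}
Let $\theta_1,\ldots,\theta_s$ be continuous homomorphisms from a compact
abelian group to $\T$. Let $\Lambda$ be the number of $\bh\in\Z^s$ with
$|h_i|\le H$ and $\sum h_i\theta_i=0$. Then the set on which
$\|\theta_i\|\le1/(4H)$ for all $i$ has measure $\asymp H^{-s}\Lambda$.
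\end{lemma}

\begin{proof}
For the upper bound, integrate $\prod\phi_H(\theta_i)$. For the lower bound use
instead the function $\max\{0,1-4H\|\theta\|\}$. Its Fourier coefficients are
non-negative and summable, and are $\gg1/H$ for $|h|\le H$.
\end{proof}

Fix a prime $\ell>k$ and a finite extension $\K$ of $\Q_\ell$. Let $\cO$ be its
ring of integers, $\varpi$ a uniformiser, and $q$ the order of the residue
field. A \emph{ball of level $b$} is a set $I=\xi+\varpi^b\cO$ with $\xi\in\cO$.
When $1\le j\le k$ and $u\in\K^j$, let $Q\mapsto u[Q]$ be the linear functional
on polynomials of degree at most $j$ given by $u[1]=1$ and $u[z^i]=u_i$. Put
\[
\Theta_j(I)=\{u\in\K^j:u[(z-\xi)^i]\in\varpi^{ib}\cO\ (1\le i\le j)\}.
\]
By the binomial theorem this set does not depend on the centre $\xi$, and it
increases with $I$. It contains $(x,\ldots,x^j)$ for $x\in I$, and it is
invariant under translation by $\varpi^{jb}\cO^j$.

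Let $\pi:\Z^R\to\K^j$ be \emph{affine}, meaning that it is the sum of a
homomorphism $\pi_0$ and a constant. A family of continuous functions $f_I$ on
$\T^R$, indexed by the balls of level $b$, is \emph{adapted} to $\pi$ if $\pi$
maps the spectrum of each $f_I$ into $\Theta_j(I)$. Put
$\kappa_j=\frac12j(j+1)$. Let $D_j(b)$ be the least number such that, for all
$R$, all $\pi$ and all adapted families,
\[
\Bigl\|\sum_If_I\Bigr\|_{2\kappa_j}^2\le D_j(b)^2\sum_I\|f_I\|_{2\kappa_j}^2 .
\]
One has $1\le D_j(b)\le q^{b/2}$.

\begin{lemma}\label{l2.2}
Let $(f_I)$ be a family of level $b$ adapted to $\pi$.
\begin{enumerate}
\item[(a)] If $J$ is a ball of level $a\le b$, then
\[
\Bigl\|\sum_{I\subseteq J}f_I\Bigr\|_{2\kappa_j}^2
\le D_j(b-a)^2\sum_{I\subseteq J}\|f_I\|_{2\kappa_j}^2 .
\]
\item[(b)] Let $G\subset\T^R$ be the annihilator of
$\pi_0^{-1}(\varpi^{jb}\cO^j)$. If $W\ge0$ is continuous and $G$-invariant, then
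\[
\Bigl(\int\Bigl|\sum_If_I\Bigr|^{2\kappa_j}W\Bigr)^{1/\kappa_j}
\le D_j(b)^2\sum_I\Bigl(\int|f_I|^{2\kappa_j}W\Bigr)^{1/\kappa_j}.
\]
The same holds with the weighted integrals replaced by averages over any coset
of $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
When $J=\xi+\varpi^a\cO$, the substitution $z\mapsto(z-\xi)/\varpi^a$ induces an
affine map of $\K^j$ taking $\Theta_j(I)$ to $\Theta_j((I-\xi)/\varpi^a)$. This
gives (a). For (b), observe that the functions $f_IW^{1/(2\kappa_j)}$ are again
adapted. The last assertion follows on letting $W$ concentrate on a coset.
\end{proof}

\section{The efficient congruencing argument}
The inequality proved in this section is a local form of the main conjecture in
Vinogradov's mean value theorem, and is essentially known (see \cite{BDG,Woo3}
and, for $\Q_\ell$, \cite{JL}). We include a proof because we need it over $\K$
in the form just described. The method is that of Wooley \cite{Woo1,Woo2,Woo3},
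and the iteration is arranged as by Guo, Li, Yung and Zorin-Kranich
\cite{GLYZ}.

Consider an adapted family of level $B$, with $j=k$. For a ball $J$ of level at
most $B$, write
\[
f_J=\sum_{I\subseteq J}f_I,\qquad
\rho_J^2=\sum_{I\subseteq J}\|f_I\|_{2\kappa}^2,\qquad F_J=|f_J|/\rho_J,
\]
with $F_J=0$ if $\rho_J=0$. When $0\le l<k$ and $1\le a,b\le B$, put
\[
M_l(a,b)=\sup\int F_I^{2\kappa_l}F_J^{2\kappa-2\kappa_l}.
\]
The supremum is over all adapted families of level $B$, and all balls $I$ and $J$
of levels $a$ and $b$ that lie in distinct classes modulo $\varpi$. Note that
$M_l(a,b)\ge1$.

\begin{lemma}\label{l3.1}
Suppose that $1\le l<k$, $a+d\le B$, $0\le ld\le a$ and $l(a+d)\le(k-l+1)b$.
Then $M_l(a,b)\le D_l(d)^{2\kappa_l}M_l(a+d,b)$.
\end{lemma}

\begin{proof}
After a translation we have $J=\varpi^b\cO$ and $I=\xi+\varpi^a\cO$, with $\xi$
a unit. We first eliminate the powers of low degree, as in
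\cite[Lemma 3.2]{Woo2}. Since $z$ is invertible in $\cO[z]/(z-\xi)^l$, for
$1\le i\le l$ there is $R_i\in\cO[z]$, of degree less than $l$, with
\[
z^{k-l}R_i(z)\equiv i(z-\xi)^{i-1}\pmod{(z-\xi)^l}.
\]
Let $Q_i$ be the primitive of $z^{k-l}R_i$ that vanishes at $\xi$. As $\ell>k$,
it is an $\cO$-linear combination of $1,z^{k-l+1},\ldots,z^k$. Moreover,
$Q_i-(z-\xi)^i$ is an $\cO$-linear combination of the $(z-\xi)^t$ with
$l<t\le k$. Define an affine map $\pi':\Z^R\to\K^l$ by
\[
\pi'(v)=\bigl(\varpi^{-ia}\,\pi(v)[Q_i]\bigr)_{1\le i\le l}.
\]

Let $I'\subseteq I$ have level $a+d$. For $u\in\Theta_k(I')$ one has
\[
\varpi^{-ia}u[Q_i]\equiv u\bigl[((z-\xi)/\varpi^a)^i\bigr]\pmod{\varpi^a}.
\]
Since $a\ge ld$, the map $\pi'$ takes the spectrum of $f_{I'}$ into
$\Theta_l((I'-\xi)/\varpi^a)$. On the other hand, when $u,u'\in\Theta_k(J)$, one
has $u[Q_i]\equiv u'[Q_i]$ modulo $\varpi^{(k-l+1)b}$. Since
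$(k-l+1)b-la\ge ld$, the linear part of $\pi'$ takes the spectrum of $|f_J|^2$
into $\varpi^{ld}\cO^l$. We may therefore apply Lemma \ref{l2.2}(b) in degree
$l$, with $W=F_J^{2\kappa-2\kappa_l}$. As $\sum\rho_{I'}^2=\rho_I^2$, the lemma
follows.
\end{proof}

\begin{lemma}\label{l3.2}
One has $D_k(B)\ll q^{\eps B}$.
\end{lemma}

\begin{proof}
When $k=1$ this is orthogonality. Suppose that $k\ge2$, and that the result
holds in all smaller degrees. For $0<x,y<1$ put
\[
\lambda=\limsup_{B\to\infty}\frac{\log D_k(B)}{B\log q},\qquad
\omega_l(x,y)=\limsup_{B\to\infty}
\frac{\log M_l(\lceil xB\rceil,\lceil yB\rceil)}{2\kappa B\log q}.
\]
We claim that
\begin{equation}\label{3.1}
\lambda-x-y\le\omega_l(x,y)\le\lambda\quad\text{and}\quad
\omega_0(x,y)\le\lambda(1-y).
\end{equation}
The upper bounds follow from H\"older's inequality and Lemma \ref{l2.2}(a). For
the lower bound, expand $|f_\cO|^2$ over pairs of balls of level $1$, and take
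norms in $L^\kappa$. Cauchy's inequality gives
$\int(F_IF_J)^\kappa\le M_l(1,1)$ for $I\ne J$, and so
\[
D_k(B)^2\le D_k(B-1)^2+qM_l(1,1)^{1/\kappa}.
\]
The triangle inequality gives $M_l(1,1)\le q^{2\kappa(a+b)}M_l(a,b)$, and
(\ref{3.1}) follows.

Write $r_l=(k-l+1)/l$ for $1\le l<k$. If $x\le r_ly<1$, then a bounded number of
applications of Lemma \ref{l3.1} raises the first level from $\lceil xB\rceil$
to within $1$ of $\lceil r_lyB\rceil$. The triangle inequality supplies any
remaining step at bounded cost. The inductive hypothesis therefore gives
$\omega_l(x,y)\le\Omega_l(y)$, where $\Omega_l(y)=\omega_l(r_ly,y)$. We also put
$\Omega_0(y)=\lambda(1-y)$.

With $\theta=1/(k-l+1)$, one has
$\kappa_l=\theta(\kappa-\kappa_{k-l})+(1-\theta)\kappa_{l-1}$. By H\"older's
inequality,
\[
M_l(a,b)\le M_{k-l}(b,a)^\theta M_{l-1}(a,b)^{1-\theta}.
\]
Now $r_lr_{k-l}\ge1$, and $r_l\le r_{l-1}$ when $l\ge2$. Hence, for small $y$,
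\[
\Omega_l(y)\le\theta\,\Omega_{k-l}(r_ly)+(1-\theta)\Omega_{l-1}(y).
\]
The numbers $\Delta_l=\liminf_{y\to0}(\lambda-\Omega_l(y))/y$ are finite by
(\ref{3.1}), and they satisfy
\[
\Delta_l\ge\frac1l\Delta_{k-l}+\frac{k-l}{k-l+1}\Delta_{l-1}\quad(1\le l<k).
\]
On summing over $l$, each of $\Delta_1,\ldots,\Delta_{k-1}$ occurs with
coefficient $1$ on both sides. Thus $\lambda=\Delta_0\le0$.
\end{proof}

\section{A weighted mean value estimate}
A finite non-empty set $V\subset\Q^R$ is \emph{$B$-admissible} if there is a
$\Q$-linear map $\pi:\Q^R\to\K^{k+1}$ with $\pi(v)=\gamma(z_v)$ for $v\in V$,
where the $z_v$ lie in $\cO$ and are pairwise incongruent modulo $\varpi^B$. In
particular, $|V|\le q^B$. Admissibility is preserved on clearing denominators,
so in \S\S4 and 5 we take $V\subset\Z^R$ to be $B$-admissible. For
$\alpha\in\T^R$ we put
\[
S_\delta(\alpha)=\{v\in V:\|\alpha\cdot v\|\le\delta\}\quad\text{and}\quad
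Z_\delta(\alpha)=|S_\delta(\alpha)|.
\]

The next lemma is a refined decoupling inequality, in the sense of
\cite{GIOW,CLPY}, for the cone over the moment curve. The passage from curve to
cone by repeated rescaling is an idea of Pramanik and Seeger \cite{PS}.

\begin{lemma}\label{l4.1}
For each $\eps>0$ there is a natural number $c=c(k,\K,\eps)$ with the following
property. Let $h_0$ be a non-zero integer. Let $\psi$ and $w$ be trigonometric
polynomials on $\T$ with $w>0$ and $|\psi|\le w$, whose spectra lie in
$h_0(1+\ell^c\Z_\ell)$ and $h_0\ell^c\Z_\ell$ respectively. Then
\[
\int_{\T^R}\Bigl|\sum_{v\in V}\psi(\alpha\cdot v)\Bigr|^{2\kappa}
\Bigl(\sum_{v\in V}w(\alpha\cdot v)\Bigr)^{1-\kappa}d\alpha
\ll q^{\eps B}|V|\int_\T w^{\kappa+1}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{l3.2} we may fix $b\ge1$ with $D_k(b)^{2\kappa}\le q^{\eps b}$.
Put $c=kb$. For a ball $J$, let $f_J$ and $W_J$ be the sums of
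$\psi(\alpha\cdot v)$ and $w(\alpha\cdot v)$ over those $v$ with $z_v\in J$, and
put $U(J)=\int|f_J|^{2\kappa}W_J^{1-\kappa}$. Balls containing no $z_v$ are
ignored.

Let $J=\xi+\varpi^a\cO$, and let $I$ run over its sub-balls of level $a+b$.
Write $z'=(z-\xi)/\varpi^a$. Let $\pi'$ be the composite of $h_0^{-1}\pi$ with
the linear map that takes $\gamma(z)$ to $(z',\ldots,z'^k)$ for every $z$. When
$z_v\in J$, the vector $\pi'(hv)$ is congruent modulo $\varpi^{kb}$ to
$(z_v',\ldots,z_v'^k)$ for $h$ in the spectrum of $\psi$, and to zero for $h$ in
the spectrum of $w$. Thus the $f_I$ form a family of level $b$ adapted to
$\pi'$, and each $W_I$ is constant on the cosets of the group $G$ of Lemma
\ref{l2.2}(b). Write $\E$ for the average over such a coset. That lemma and
H\"older's inequality give
\[
\E|f_J|^{2\kappa}
\le q^{\eps b}\Bigl(\sum_I(\E|f_I|^{2\kappa})^{1/\kappa}\Bigr)^\kappa
\le q^{\eps b}W_J^{\kappa-1}\sum_IW_I^{1-\kappa}\,\E|f_I|^{2\kappa}.
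\]
Hence $U(J)\le q^{\eps b}\sum_IU(I)$. After $\lceil B/b\rceil$ iterations,
starting from $J=\cO$, each ball contains a single $z_v$ and contributes at most
$\int w^{\kappa+1}$.
\end{proof}

\begin{lemma}\label{l4.2}
When $0<\delta\le\frac14$, one has
\[
\int_{Z_\delta\ge64\delta|V|}Z_\delta^{\kappa+1}
\ll(q^B/\delta)^\eps\,\delta|V|.
\]
\end{lemma}

\begin{proof}
Put $H=\lfloor1/(4\delta)\rfloor$, so that $4/H\le32\delta$, and define
\[
w_t(\theta)=\ell^{-t}\sum_{r=1}^{\ell^t}\phi_H(\theta+r/\ell^t),\qquad
\Phi_t(\alpha)=\sum_{v\in V}w_t(\alpha\cdot v).
\]
Thus $w_t$ consists of the terms of $\phi_H$ whose frequencies are divisible by
$\ell^t$. Let $T$ be the least natural number with $\ell^T\ge H$. Then
$\Phi_t=4|V|/H$ for $t\ge T$. Write $\Phi=\max_t\Phi_t$, and note that
$\Phi\ge\Phi_0\ge Z_\delta$.

Take $c$ from Lemma \ref{l4.1}. For $0\le t<T$ and $1\le r\le\ell^c$ with
$\ell\nmid r$, let $\psi_{t,r}$ consist of the terms of $\phi_H$ with
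frequencies congruent to $r\ell^t$ modulo $\ell^{t+c}$. This is an average of
the translates that define $w_{t+c}$, twisted by a character, and so
$|\psi_{t,r}|\le w_{t+c}$. Also $w_t-w_{t+1}=\sum_r\psi_{t,r}$.

If $Z_\delta\ge64\delta|V|$, then $\Phi\ge2\Phi_T$, whence
$\sum_{t<T}|\Phi_t-\Phi_{t+1}|\ge\frac12\Phi$. At such points we also have
$\Phi_{t+c}+\delta|V|\le2\Phi$. Therefore
\[
Z_\delta^{\kappa+1}\le\Phi^{2\kappa}\Phi^{1-\kappa}
\ll T^{2\kappa}\sum_{t,r}\Bigl|\sum_{v}\psi_{t,r}(\alpha\cdot v)\Bigr|^{2\kappa}
(\Phi_{t+c}+\delta|V|)^{1-\kappa}.
\]
We now apply Lemma \ref{l4.1} with $h_0=r\ell^t$ and $w=w_{t+c}+\delta$, for
which $\int w^{\kappa+1}\ll\delta$.
\end{proof}

\section{The dilation process}
Lemma \ref{l4.2} is most efficient when $Z_\delta$ is comparable to its mean. We
reach that situation by increasing $\delta$, and gain a Jacobian factor in doing
so. Multiplication by primes plays a similar role in Knudsen's treatment
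\cite{Knu} of the linear case.

\begin{lemma}\label{l5.1}
There is a number $C_1=C_1(k)$ such that, when
$L\ge C_1\max\{1,\delta|V|\}$, one has
\[
\mes\{Z_\delta\ge L\}\ll q^{\eps B}(\delta|V|)^{k+1}L^{-s_0}.
\]
\end{lemma}

\begin{proof}
We may suppose that $L\le|V|$. Any $k+1$ elements of $V$ are linearly
independent, since their images under $\pi$ are. We may therefore fix a subspace
$E\subseteq\R^R$ of dimension $k+1$ on which any $k+1$ of the linear forms
$v\in V$ restrict to a basis of the dual space. Say that a $(k+1)$-subset $Y$ of
$V$ \emph{governs} $v$ if $v|_E=\sum_{y\in Y}c_y\,y|_E$ with all $|c_y|\le1$.
Among any $k+2$ elements of $V$, one is governed by the others, namely one with
largest coefficient in their linear relation on $E$.

Put $\theta=1/(4k+8)$, and suppose that $n=Z_\delta(\alpha)\ge L$. When $C_1$ is
large, $\binom n{k+2}\ge2\theta n\binom n{k+1}$. It follows that at least
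$\theta\binom n{k+1}$ subsets $Y$ of $S_\delta(\alpha)$ govern at least
$\theta n$ elements of $S_\delta(\alpha)$. Let $G_Y$ be the set of $\alpha$ for
which $Y\subseteq S_\delta(\alpha)$ and $Y$ governs at least $\theta L$ elements
of $S_\delta(\alpha)$. We have shown that
\begin{equation}\label{5.1}
L^{k+1}\mes\{Z_\delta\ge L\}\ll\sum_Y\mes G_Y .
\end{equation}

Put $\delta'=\theta L/(64|V|)$ and $J=\delta'/((k+1)\delta)$, so that $J\ge1$
when $C_1$ is large. For $\alpha\in G_Y$, let $\beta\in E$ be the vector such
that, for each $y\in Y$, the number $\beta\cdot y$ is the representative of
$\alpha\cdot y$ in $[-\delta,\delta]$. Define $\Psi(\alpha)=\alpha+(J-1)\beta$.
Since $\Psi(\alpha)\cdot y\equiv J\beta\cdot y\pmod1$ and $J\delta<\frac12$, one
can recover $\beta$ from $\Psi(\alpha)$. Thus $\Psi$ is injective. It is
piecewise affine, with Jacobian $J^{k+1}$. If $v\in S_\delta(\alpha)$ is
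governed by $Y$, then
\[
\|\Psi(\alpha)\cdot v\|\le\delta+(k+1)(J-1)\delta\le\delta'.
\]
At each point of $\Psi(G_Y)$ we therefore have $Y\subseteq S_{\delta'}$ and
$Z_{\delta'}\ge\theta L$. Since $\kappa\ge k$ and $1/\delta'\ll q^B$, Lemma
\ref{l4.2} yields
\[
J^{k+1}\sum_Y\mes G_Y\le\int_{Z_{\delta'}\ge\theta L}Z_{\delta'}^{k+1}
\ll q^{\eps B}L^{k+1-\kappa}.
\]
As $J\asymp L/(\delta|V|)$, the lemma follows from (\ref{5.1}).
\end{proof}

A second dilation gives the dependence on $|V|$ that will allow us to sum over
many sets $V$.

\begin{lemma}\label{l5.2}
Suppose that $s\ge\max\{R,k+1\}$ and $\nu\ge\max\{1,|V|/H\}$. The number of
solutions of $h_1v_1+\ldots+h_sv_s=0$, with $|h_i|\le H$ and with
$v_1,\ldots,v_s\in V$ spanning $\Q^R$, is
\[
\ll q^{\eps B}H^s\Bigl(\frac{|V|}{H\nu}\Bigr)^R
\bigl(\nu^s+\nu^{k+1}|V|^{s-s_0}\bigr).
\]
\end{lemma}

\begin{proof}
Let $w_\delta(\bv)$ be the measure of the set on which
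$\|\alpha\cdot v_i\|\le\delta$ for all $i$. By Lemma \ref{l2.1}, the number in
question is $\ll H^s\sum w_\delta(\bv)$, where $\delta=1/(4H)$ and the sum is
over spanning tuples. When $|V|\le6\nu$, the bound
$w_\delta(\bv)\le(2\delta)^R$ suffices.

Otherwise put $J=\nu/(\delta|V|)$, so that $J\ge1$ and $2J\delta<\frac13$. For
$\eta<\frac12$, the number $w_\eta(\bv)$ is the sum of the volumes of the convex
sets
\[
\{\alpha\in\R^R:|\alpha\cdot v_i-n_i|\le\eta\ (1\le i\le s)\},
\]
where $\mathbf n$ runs over $\Z^s$ modulo the image of $\Z^R$. If we dilate such
a set with $\eta=\delta$ by the factor $J$ about one of its points, the result
lies in the corresponding set with $\eta=2J\delta$. Hence
$w_\delta(\bv)\le J^{-R}w_{2J\delta}(\bv)$, and so
\[
\sum w_\delta(\bv)\le J^{-R}\int Z_{2J\delta}^s .
\]
Since $2J\delta|V|=2\nu$, a dyadic dissection and Lemma \ref{l5.1} show that the
last integral is $\ll q^{\eps B}(\nu^s+\nu^{k+1}|V|^{s-s_0})$.
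\end{proof}

\section{The lifting process}
An arbitrary set of $p^{1/C}$ residues need not have a model in characteristic
zero. A bounded number of residues does have one, even when relations with large
coefficients must be respected. Results of this type appear in
\cite{BGKS,Gro}. We give a proof of the form that we need, using the
ultraproduct device of Tao \cite{Tao}.

\begin{lemma}\label{l6.1}
There is a number $C=C(R,k)$ with the following property. Let $U\ge2$ be an
integer, let $p>U^C$, and let $\bc\in\F_p^R$. Then there are algebraic integers
$z_1,\ldots,z_R$, in a number field of degree at most $C$ and with all
conjugates of modulus at most $U^C$, such that
\[
g(\bz)=0\quad\Longleftrightarrow\quad g(\bc)\equiv0\pmod p
\]
for every integral form $g$ of degree at most $k$ with coefficients of modulus
at most $U$.
\end{lemma}

\begin{proof}
Suppose not. For each natural number $t$, take a counterexample
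$(U_t,p_t,\bc_t)$ with $C=t$. Fix a non-principal ultrafilter, to which the
phrase ``almost all'' will refer. Let $\Z_0$ be the ring of integer sequences of
size $U_t^{O(1)}$, two sequences being identified if they agree for almost all
$t$. As $p_t>U_t^t$, reduction embeds $\Z_0$, and hence its field of fractions
$\Q_0$, in the ultraproduct of the fields $\F_{p_t}$. Put $\bc=(\bc_t)$.

The field $\Q_0(\bc)$ has characteristic zero. It therefore has the form
$\Q_0(\boldsymbol\tau,\theta)$, where $\boldsymbol\tau=(\tau_1,\ldots,\tau_e)$
is a transcendence basis, and $\theta$ has monic minimal polynomial
$M\in\Z_0[\boldsymbol\tau][Y]$ over $\Q_0(\boldsymbol\tau)$. Some non-zero
multiple of $\bc$ equals $\mathbf a(\boldsymbol\tau,\theta)$, where the
coordinates of $\mathbf a$ lie in $\Z_0[\boldsymbol\tau,Y]$. Represent $M$ and
$\mathbf a$ by sequences $M_t$ and $\mathbf a_t$ of integer polynomials, of
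bounded degree and with coefficients of size $U_t^{O(1)}$, each $M_t$ being
monic in $Y$.

For a form $g$ as in the statement, with $U=U_t$, let $r_g$ be the class of
$g(\mathbf a_t)$ in $\Z[\boldsymbol\tau][Y]/(M_t)$. Let
$n_g\in\Z[\boldsymbol\tau]$ be the determinant of multiplication by $r_g$. There
is an integer $d$, independent of $t$ and $g$, such that $n_g$ has degree less
than $d$ and coefficients of modulus at most $U_t^d$. Put $W=U_t^d+2$ and
$\boldsymbol\tau_t=(W,W^d,\ldots,W^{d^{e-1}})$. Distinct monomials of degree
less than $d$ take distinct powers of $W$ as their values at
$\boldsymbol\tau_t$, so no non-zero $n_g$ vanishes there. Choose a root
$\theta_t$ of $M_t(\boldsymbol\tau_t,Y)$, and put
$\bz_t=\mathbf a_t(\boldsymbol\tau_t,\theta_t)$.

For large $t$, the point $\bz_t$ satisfies the required bounds on degree and
size. Some permitted form $g_t$ must therefore vanish at exactly one of $\bz_t$
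and $\bc_t$. Let $g=(g_t)$. If $g(\bc)=0$, then for almost all $t$ one has both
$g_t(\bc_t)=0$ and $r_{g_t}=0$, and the latter gives $g_t(\bz_t)=0$. If
$g(\bc)\ne0$, then for almost all $t$ one has both $g_t(\bc_t)\ne0$ and
$n_{g_t}\ne0$, and the latter gives $g_t(\bz_t)\ne0$. Each case is a
contradiction.
\end{proof}

We call $\bx\in A^R$ \emph{$T$-free} if there is no relation
$\sum h_i\gamma(x_i)=0$ in $\F_p^{k+1}$ with integers $|h_i|\le T$ not all zero.
The \emph{flat} $\cF(\bx,T)$ is the set of $y\in A$ satisfying a relation
\begin{equation}\label{6.1}
h_0\gamma(y)=\sum_{i=1}^Rh_i\gamma(x_i),\qquad1\le h_0\le T,\quad|h_i|\le T.
\end{equation}
We associate to $y$ the vector $v_y=(h_1,\ldots,h_R)/h_0\in\Q^R$. Fix an integer
$a=a(s)\ge2$ so large that the following hold for tuples of length at most $s$,
whenever $T\ge2$ and $p>T^a$.
\begin{enumerate}
\item[(F1)] If $\bx$ is $T^a$-free, then $v_y$ depends only on $y$. Moreover,
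for $y_1,\ldots,y_s\in\cF(\bx,T)$ and integers $|g_i|\le T$, one has
$\sum g_i\gamma(y_i)=0$ if and only if $\sum g_iv_{y_i}=0$.
\item[(F2)] Suppose that $\bx$ is $T^a$-free, that
$y,y_1,\ldots,y_r\in\cF(\bx,T)$, and that $v_y$ lies in the span of the
$v_{y_i}$. Then $y\in\cF(\by,T^a)$.
\item[(F3)] If the entries of $\by$ lie in $\cF(\bx,T)$, then
$\cF(\by,T)\subseteq\cF(\bx,T^a)$.
\item[(F4)] If $\bx$ is not $T$-free, then $\cF(\bx,T)\subseteq\cF(\bx',T^a)$
for some $\bx'$ obtained from $\bx$ by deleting an entry.
\end{enumerate}
These follow, in order, by clearing denominators, by Cramer's rule, by
substitution, and by elimination.

\begin{lemma}\label{l6.2}
There are a finite extension $\K$ of $\Q_\ell$ and a number $C_2$, depending
only on $s$ and $k$, with the following property. If $T\ge2$ is an integer,
$p>T^{C_2}$, $1\le R\le s$, and $\bx\in A^R$ is $T^a$-free, then the vectors
$v_y$ with $y\in\cF(\bx,T)$ are distinct, and form a $B$-admissible set for some
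$B$ with $q^B\le T^{C_2}$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{l6.1} to $\bx$, with $U=2(RT)^{k+1}$. The relation (\ref{6.1})
gives $\sum h_i=h_0$, and shows that the forms
\[
h_0^{j-1}\sum_ih_iZ_i^j-\Bigl(\sum_ih_iZ_i\Bigr)^j\quad(1\le j\le k)
\]
vanish at $\bx$. They therefore vanish at $\bz$. Writing
$\pi(v)=\sum v_i\gamma(z_i)$ and $z_y=v_y\cdot\bz$, we obtain
\begin{equation}\label{6.2}
\pi(v_y)=\gamma(z_y).
\end{equation}
If $y'\ne y$ has coefficients $h_i'$, then the form $\sum(h_0'h_i-h_0h_i')Z_i$
does not vanish at $\bx$. Hence $z_y\ne z_{y'}$.

There are only finitely many extensions of $\Q_\ell$ of each degree, so the
number field embeds in a fixed $\K$. Multiply $\bz$ by the power of $\ell$ lying
in $(T,\ell T]$. This preserves (\ref{6.2}) and ensures that $z_y\in\cO$.
Finally, $h_0h_0'(z_y-z_{y'})$ is a non-zero algebraic integer. It divides its
norm, which is a rational integer of size $T^{O(1)}$. Thus $z_y-z_{y'}$ has
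valuation $O(\log T)$.
\end{proof}

\section{The conditioning process}
We return to the random polynomial $P$, and put
\[
S=\{x\in A:\|P(x)/p\|\le1/(4H)\}\quad\text{and}\quad Z=|S|.
\]
We shall show that either $S$ contains many free tuples, or a large part of $S$
is well spread within one flat. A dichotomy of this kind underlies the inverse
Littlewood--Offord theorems of Tao and Vu \cite{TV}. We must also count the
flats without appreciable loss.

Fix $s\ge k+1$ and $0<\eps<1$, and write
\[
X=2NH,\qquad t=\lceil s/\eps\rceil,\qquad T_i=X^{a^i},\qquad
j_R=(s-1-R)(2t+2)\quad(0\le R<s).
\]
Throughout this section $p\ge X^C$, with $C$ sufficiently large in terms of $s$,
$k$ and $\eps$. When $\bx\in A^R$ is $T^a$-free, let $\cB(\bx,T)$ be the set of
$\by\in\cF(\bx,T)^R$ for which the $v_{y_i}$ form a basis of $\Q^R$.

\begin{lemma}\label{l7.1}
Let $1\le R<s$. There is a collection $\cC_R$ of pairs $(\bc,T)$, in which
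$\bc\in A^R$ is $T^a$-free, $T\ge X$ and $T^a\le T_{j_{R-1}}$, such that
\begin{equation}\label{7.1}
\sum_{(\bc,T)\in\cC_R}|\cB(\bc,T)|\ll X^\eps N^R,
\end{equation}
and such that, for each $T_{j_R+2t+1}$-free $\bx\in A^R$, the flat
$\cF(\bx,T_{j_R})$ is contained in $\cF(\bc,T)$ for some $(\bc,T)\in\cC_R$.
\end{lemma}

\begin{proof}
We use a Vitali covering argument. For each such $\bx$, the sets $\cB(\bx,T_i)$
with $j_R\le i\le j_R+2t$ increase with $i$, contain $\bx$, and have fewer than
$X^s$ elements. We may therefore assign to $\bx$ an index
$i\in\{j_R,j_R+2,\ldots,j_R+2t-2\}$ with
\[
|\cB(\bx,T_{i+2})|\le X^\eps|\cB(\bx,T_i)|.
\]
For each $i$, choose a maximal family of tuples $\bc$ of index $i$ whose sets
$\cB(\bc,T_i)$ are pairwise disjoint, and place the pairs $(\bc,T_{i+2})$ in
$\cC_R$. Disjointness gives (\ref{7.1}). If $\bx$ has index $i$, then by
maximality some $\by$ lies in $\cB(\bx,T_i)\cap\cB(\bc,T_i)$ for a chosen $\bc$.
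By (F2) and (F3),
\[
\cF(\bx,T_i)\subseteq\cF(\by,T_{i+1})\subseteq\cF(\bc,T_{i+2}).\qedhere
\]
\end{proof}

\begin{lemma}\label{l7.2}
Put $\mu=N/H$, $\nu=\max\{1,\mu\}$, $\eta=1/(4\log_2(2N))$ and
$Z_0=2k\eta^{1-s}$. Then
\[
\E\bigl(Z^s\mathbf 1_{Z>Z_0}\bigr)\ll X^{3\eps}(\mu/\nu)^{k+1}\,\Xi,
\quad\text{where}\quad\Xi=\nu^s+\nu^{k+1}N^{s-s_0}.
\]
\end{lemma}

\begin{proof}
For $0\le R<s$, put
\[
\sigma_R=\max_{\bx\in A^R}|S\cap\cF(\bx,T_{j_R})|,
\]
so that $\sigma_0=0$. Suppose that $Z>Z_0$. Define the \emph{rank} of $S$ to be
the least $R<s$ with $\sigma_R\ge\frac12\eta^{s-1-R}Z$, or to be $s$ if there is
no such $R$. A flat generated by at most $k$ points contains no others, so
$\sigma_R\le k$ for $R\le k$. The rank is therefore at least $k+1$.

If the rank is $s$, then $\sigma_{s-1}<\frac12Z$. Choose the entries of a tuple
successively from $S$, each outside the flat generated by its predecessors with
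parameter $X$. This gives at least $(Z/2)^s$ tuples in $S^s$ that are $X$-free.
By Lemma \ref{l2.1}, a given $X$-free tuple lies in $S^s$ with probability
$O(H^{-s})$. The contribution of this case is thus $O(\mu^s)$, which is
acceptable.

Now fix $R$ with $k<R<s$. We first prune the flats of Lemma \ref{l7.1}, in a
manner independent of $P$. Given $(\bc,T)\in\cC_R$, start from $\cF(\bc,T)$.
Whenever a proper subspace of $\Q^R$ contains the vectors $v_y$ of more than
half of the remaining points, delete those points. After at most $\log_2(2N)$
steps we are left with a set $\cF^*(\bc,T)$, possibly empty. By choosing bases
from this set one element at a time, we see that
\begin{equation}\label{7.2}
|\cF^*(\bc,T)|^R\le2^R|\cB(\bc,T)|.
\end{equation}

Suppose that $S$ has rank $R$, and take $\bx$ for which
$S'=S\cap\cF(\bx,T_{j_R})$ has $\sigma_R$ elements. The minimality of $R$ gives
$\sigma_{R-1}<\eta|S'|$. By (F4), it follows that $\bx$ is
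$T_{j_R+2t+1}$-free. Hence $S'\subseteq\cF(\bc,T)$ for some $(\bc,T)\in\cC_R$.
By (F2), the points of $\cF(\bc,T)$ whose vectors lie in a given proper subspace
belong to a flat $\cF(\by,T_{j_{R-1}})$ with $\by\in A^{R-1}$. So at most
$\eta|S'|$ of them lie in $S'$. In particular, the pruning removes at most a
quarter of $S'$. It follows that at least $(|S'|/2)^s\gg\eta^{s^2}Z^s$ tuples
$\by\in(S\cap\cF^*(\bc,T))^s$ have vectors spanning $\Q^R$.

The contribution of rank $R$ is therefore
\[
\ll X^\eps\sum_{(\bc,T)\in\cC_R}\
\sum_{\substack{\by\in\cF^*(\bc,T)^s\\ \text{spanning}}}\PP(\by\in S^s).
\]
By Lemma \ref{l2.1} and (F1), the inner sum is at most $O(H^{-s})$ times the
number of solutions considered in Lemma \ref{l5.2}, with
$V=\{v_y:y\in\cF^*(\bc,T)\}$. By Lemma \ref{l6.2}, this set, if non-empty, is
$B$-admissible with $q^B$ at most a fixed power of $X$. We apply Lemma
\ref{l5.2} with a correspondingly smaller value of $\eps$. Note that
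$\nu^{k+1}|V|^{s-s_0}\le\Xi$, whether or not $s\ge s_0$. In view of (\ref{7.1})
and (\ref{7.2}), the contribution is
\[
\ll X^{2\eps}\,\Xi\sum_{(\bc,T)\in\cC_R}
\Bigl(\frac{|\cF^*(\bc,T)|}{H\nu}\Bigr)^R\ll X^{3\eps}(\mu/\nu)^R\,\Xi .
\]
Since $R\ge k+1$ and $\mu\le\nu$, the proof is complete.
\end{proof}

\section{The mean value estimate and the maximum load}

\begin{proof}[Proof of Theorem \ref{t1}]
When $s\le k$, linear independence shows that the $h_i$ attached to each value
of $x$ in (\ref{1.1}) sum to zero. There are then $O(N^s+NH^{s-1})$ solutions.
When $s>k$, Lemma \ref{l2.1} gives $T_{s,k}(A;H)\ll H^s\,\E Z^s$. The values
$Z\le Z_0$ contribute at most $Z_0^{s-1}\E Z\ll X^\eps\mu$ to this expectation.
By Lemma \ref{l7.2}, therefore,
\[
\E Z^s\ll X^{3\eps}\bigl(\mu+\mu^s+\mu^{k+1}N^{s-s_0}\bigr).
\]
The theorem follows on recalling that $\mu=N/H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2} and Corollary \ref{c3}]
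Take $H=m$ and $s=s_0$. Under either rule in (\ref{1.2}), the values of $P$
assigned to a given cell form an arithmetic progression with at most $p/m+1$
terms. This is covered by three affine images of
$\{y\in\F_p:\|y/p\|\le1/(4m)\}$. An invertible affine change of the values of
$P$ preserves its distribution. The load is thus at most a sum of three random
variables, each distributed as $Z$.

When $L>3Z_0$, the required bound follows from Lemma \ref{l7.2} and Markov's
inequality. When $k+1\le L\le3Z_0$, we have $L^{s_0}\ll m^\eps$, and
independence bounds the probability by $(2N/m)^{k+1}$. This proves Theorem
\ref{t2}. When $m=N$, the expected maximum load is consequently
\[
\ll1+\sum_{L>k}\min\{1,N^{1+\eps}L^{-s_0}\}\ll N^{1/s_0+\eps}.\qedhere
\]
\end{proof}

\section{Linear probing}
Theorem \ref{t4} allows no loss of $m^\eps$, so we must save a power of $m$ in
counting the relations among $k+2$ distinct points. In this section $N\le m$ and
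$p\ge m^C$, with $C$ a large absolute constant. When $k=2$ we consider the
system
\begin{equation}\label{9.1}
\sum_{i=1}^4h_i\gamma(x_i)=0\qquad(x_i\in A).
\end{equation}
When $k=3$ we fix $x_0\in\F_p$, and consider instead
\begin{equation}\label{9.2}
\sum_{i=1}^4h_i(\gamma(x_i)-\gamma(x_0))=0\qquad(x_i\in A\setminus\{x_0\}).
\end{equation}
Let $W(t)$ count the solutions in which the $x_i$ are distinct, $\bh$ is
primitive, and $0<|h_i|\le t$.

\begin{lemma}\label{l9.1}
In both cases one has $W(t)\ll t\,m^{3-1/16}$ for $1\le t\le m$.
\end{lemma}

\begin{proof}
Given $\bh$, $x_1$ and $x_2$, the linear and quadratic equations leave at most
two choices for a pair of distinct elements $x_3,x_4$. Thus $W(t)\ll m^2t^4$,
which suffices when $t\le m^{1/4}$.

Suppose that $t>m^{1/4}$. Fix the $k+1$ points other than $x_4$, and call them
$c_1,\ldots,c_{k+1}$. Their coefficients in the relation form a primitive vector
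$\bg\in\Z^{k+1}$ with $|g_i|\le4t$, and $\bg$ determines $h_4$ and $x_4$. Apply
Lemma \ref{l6.1} to $\bc$, with $U$ a suitable fixed power of $m$. The $z_i$ are
distinct and, as in (\ref{6.2}), the vector $\sum g_i\gamma(z_i)$ is a non-zero
multiple of a value of $\gamma$. Thus $\bg$ lies on a rational normal curve of
degree $k$ in $\PP^k$ that depends only on $\bc$.

Heath-Brown \cite[Theorem 5]{HB} has shown that an irreducible curve of degree
$d$ in $\PP^3$, not necessarily defined over $\Q$, has
$O_{d,\eps}(t^{2/d+\eps})$ rational points of height at most $t$. When $k=3$ we
therefore obtain $W(t)\ll m^3t^{3/4}\le t\,m^{3-1/16}$.

When $k=2$, the curve is the smooth conic $\sum_{i<j}(z_i-z_j)^2g_ig_j=0$. If it
is not defined over $\Q$, its rational points also lie on a distinct conjugate
conic, and number at most $4$. Otherwise, with $\rho=(z_1-z_3)/(z_1-z_2)$, both
$\rho^2$ and $(1-\rho)^2$ are rational, and hence so is $\rho$. There are then
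pairwise coprime non-zero integers $d_i$, of size $m^{O(1)}$, with
$\sum d_i=\sum d_iz_i=0$. The equation becomes $\sum d_i^2/g_i=0$.

Let $(y_1,y_2,y_3)$ be a primitive integer vector proportional to
$(d_i^2/g_i)_i$. Its coordinates sum to zero, and so are pairwise coprime. Put
$e_i=\gcd(d_i^2,y_i)$ and $u_i=y_i/e_i$. Then
\[
e_1u_1+e_2u_2+e_3u_3=0\quad\text{and}\quad|g_1|=(d_1^2/e_1)|u_2u_3|.
\]
Label the indices so that $|d_1|$ is largest. There are $O(m^\eps)$ choices for
the $e_i$ and for the dyadic ranges of $|u_2|$ and $|u_3|$. For each choice,
$(u_2,u_3)$ is a primitive vector of a lattice of determinant $e_1$, lying in a
symmetric box of area $O(te_1/d_1^2)$. So there are $O(m^\eps(1+t/d_1^2))$
possibilities for $\bg$. If $|d_1|\le m^{1/4}$, then $\sum d_ic_i=0$ by Lemma
\ref{l6.1}, and this happens for only $O(m^{5/2})$ triples $\bc$. Altogether,
\[
W(t)\ll m^\eps(m^3+tm^{5/2})\ll t\,m^{11/4+\eps}.\qedhere
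\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
Implicit constants may now depend on $\tau$. We use the fourth moment argument
of \cite{PPR}. A \emph{run} is a maximal block of occupied cells. If it has
length $l$, then exactly $l$ keys hash into it. Let $l(i)$ be the length of the
run containing the cell $i$, or $0$ if that cell is vacant. The cost of building
the table is at most $\sum_il(i)$, and an operation on a key $x_0$ costs at most
$1+l(\hh(x_0))$. It therefore suffices to prove that $\E\,l(i)\ll1$ for each
cell $i$, where for $k=3$ all expectations are conditional on $P(x_0)$.

Let $8/\tau\le L\le m$, and suppose that $l=l(i)$ lies in $[L,2L)$. Round the
endpoints of the run outwards to multiples of $\tau L/8$, and divide by $m$. We
obtain one of $O(1)$ arcs of $\T$, of length at most $(l+\tau L/4)/m$, which
contains at least $l$ of the values $P(x)/p$. Put
$H=\lceil4m/(\tau L)\rceil\le m$. By Selberg's construction (see
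\cite[Chapter 1]{Mon}), the indicator function of an arc is majorised by a
trigonometric polynomial $\phi$ of degree at most $H$, whose mean exceeds the
length of the arc by $1/(H+1)$. Thus
\[
N\widehat\phi(0)\le l-\tfrac12\tau L\quad\text{and}\quad
|\widehat\phi(h)|\le\widehat\phi(0)\ll L/m.
\]
Let $Y$ be the sum of $\phi(P(x)/p)-\widehat\phi(0)$ over $x\in A$, omitting
$x_0$ when $k=3$. On the event under consideration, $Y\ge\frac14\tau L$.

By orthogonality, $\E Y^4$ is at most $O((L/m)^4)$ times the number of solutions
of (\ref{9.1}) or (\ref{9.2}) with $0<|h_i|\le H$. If the $x_i$ are not
distinct, then the $h_i$ attached to each value sum to zero, and there are
$O(m^2H^2)$ such solutions. For the others, remove the common factor of the
$h_i$ and dissect dyadically. By Lemma \ref{l9.1}, their number is
\[
\ll\sum_{t=2^{-j}H\ge1}(H/t)W(t)\ll Hm^{3-1/20}.
\]
Hence $\E Y^4\ll L^2+L^3m^{-1/20}$, and so
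\[
\PP(L\le l(i)<2L)\ll L^{-2}+L^{-1}m^{-1/20}.
\]
On multiplying by $L$ and summing dyadically, we find that $\E\,l(i)\ll1$.
\end{proof}

It remains to confirm that (a) fails for $k=1$. We adapt an example from
\cite{PT}. Take $A=\{1,\ldots,N\}$ with $N$ large, $m=2N$, $p\ge m^2$ and
$P(x)=\alpha x+\beta$. Suppose that $|\alpha/p-r/d|\le1/(16dN)$, where
$0<r<d\le\sqrt N$ and $(r,d)=1$. Each residue class modulo $d$ contains at least
$N/d-1$ keys, and these hash into at most $N/(8d)+2$ consecutive cells. Building
the table then costs $\gg N^2/d$. These events are disjoint, and each has
probability $\gg1/(dN)$. Summing over $r$ and $d$, we see that the expected cost
is $\gg N\log N$.

\end{document}
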